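\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\bO}{\mathbf{O}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\loc}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}

\title[A Hilbert basis theorem for off-diagonal tensors]{A Hilbert basis theorem for off-diagonal tensors of bounded rank: Rees algebras, implicitization and factor analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In characteristic zero, we prove that every FI-algebra generated by finitely many off-diagonal tensors of bounded rank is noetherian. In particular, every subalgebra of Cohen's infinite polynomial ring generated by finitely many orbits of the symmetric group is noetherian and finitely presented up to symmetry. This solves the Rees algebra problem of Nagpal, Snowden and Yu, proves the kernel conjecture of Draisma, Eggermont, Farooq and Meier in characteristic zero, and answers the finiteness question of Drton, Sturmfels and Sullivant for Gaussian factor analysis with any number of factors. The statements on Rees algebras and kernels are shown to fail in every positive characteristic.
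\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a noetherian ring and $\fS$ the infinite symmetric group. Cohen \cite{Co1,Co2} proved that
\[
R=K[x_{a,i} : 1\le a\le k,\ i\ge 1]
\]
is noetherian up to the action of $\fS$ on the index $i$. See also \cite{AH,HS}, and \cite{NR} for modules. The theorem fails for variables with two infinite indices: the cycles $y_{12}y_{23}\cdots y_{n1}$ generate an $\fS$-ideal of $K[y_{ij}]$ that is not generated by finitely many orbits. So, unlike Hilbert's theorem, Cohen's theorem does not cover finitely generated subalgebras of $R$. Both blowing up and taking the image of a morphism lead out of its scope. This paper supplies the missing basis theorem.

\subsection{Definitions}
An \emph{FI-algebra} $B$ is a functor from finite sets and injections to commutative $K$-algebras. A \emph{tensor of width $d$} in $B$ is an element $y\in B([d])$, where $[d]=\{1,\dots,d\}$. It has an \emph{entry} $y_{i_1\dots i_d}\in B(I)$ for each tuple of \emph{distinct} elements of $I$. A set of tensors \emph{generates} $B$ if their entries generate every $B(I)$. A $B$-module is a functor $X$ with compatible $B(I)$-module structures on the $X(I)$. We call $B$ \emph{noetherian} if submodules of finitely generated $B$-modules are finitely generated.

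For $p\in[d]$, the $p$th \emph{flattening} of $y$ is a partially defined matrix. Its rows are the $(d-1)$-tuples $e$ of distinct elements of $I$, and its columns are the elements $l\in I$. Its $(e,l)$ entry is defined when $l\notin e$, and is the entry of $y$ obtained by inserting $l$ into $e$ in position $p$. A minor is \emph{admissible} if all its entries are defined. We say that $y$ has \emph{rank at most $\rho$} if the admissible $(\rho+1)$-minors of all its flattenings vanish, for all $I$. Tensors of width at most one always have finite rank.

\subsection{Three problems and what was known}

\emph{Rees algebras.} In their program on the structure of equivariant $R$-modules, Nagpal, Snowden and Yu \cite[\S9.2]{NSY} ask whether the Rees algebra of every $\fS$-ideal of $K[x_1,x_2,\dots]$ is noetherian. They call this ``an interesting and important open problem''. They prove it for the ideals $\fh_s=(x_i^{s+1})_{i\ge 1}$, and note that the case of monomial ideals follows from \cite{DEKL}.

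\emph{Implicitization.} Let $\varphi\colon B\to B'$ be a morphism of finitely generated FI-algebras over a noetherian ring, with $B'$ generated in width at most one. Draisma, Eggermont, Farooq and Meier \cite[\S1.1]{DEFM} conjecture that $\ker\varphi$ is finitely generated. They prove this up to radical, and show that the image is topologically noetherian. The question was raised earlier, for polynomial rings, by Draisma, Eggermont, Krone and Leykin \cite{DEKL}, who settled the case of monomial maps. In characteristic zero, Draisma \cite{Dr} proved noetherianity for rings of invariants of reductive groups. In positive characteristic, non-noetherian subalgebras of $R$ are known \cite{CK}, but the question on kernels was left open.

\emph{Factor analysis.} Let $\mathfrak p_{k,n}$ be the ideal of polynomial relations among the entries of $\Sigma=\Lambda\Lambda^{\top}+\Psi$, where $\Lambda$ is an $n\times k$ matrix and $\Psi$ is diagonal. Drton, Sturmfels and Sullivant \cite[Question~29]{DSS} asked whether, for fixed $k$, these ideals stabilize up to symmetry as $n$ grows. This was known for $k=1$ \cite{dLST}, for $k=2$ by a computer calculation \cite{BD}, and set-theoretically for all $k$ \cite{Dr}.

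\subsection{Results}

\begin{maintheorem}\label{A}
Let $K$ be a noetherian $\QQ$-algebra. Every FI-algebra over $K$ generated by finitely many tensors of finite rank is noetherian. It remains noetherian when restricted to the category of totally ordered finite sets and increasing injections.
\end{maintheorem}

\begin{maintheorem}\label{B}
Let $K$ be a noetherian ring.
\begin{enumerate}
\item Suppose $K$ is a $\QQ$-algebra. If $B$ is a finitely generated FI-algebra and $B'$ is generated in width at most one, then every morphism $B\to B'$ has finitely generated kernel and noetherian image.
\item If $K$ is not a $\QQ$-algebra, the conjecture of \cite{DEFM} is false over $K$. Over a field of characteristic $p>0$, it fails for a map from a polynomial FI-algebra to $I\mapsto K[x_i,t_i:i\in I]$.
\end{enumerate}
\end{maintheorem}

\begin{maintheorem}\label{C}
Work over a field of characteristic zero and fix $k$. There is an $n_0$ such that, for all $n\ge n_0$, the ideal $\mathfrak p_{k,n}$ is generated by the $S_n$-translates of $\mathfrak p_{k,n_0}$. For each $j$, the $j$th syzygies of $\mathfrak p_{k,n}$ are generated in degrees bounded independently of $n$. Each graded Betti number is a polynomial in $n$ for $n\gg0$.
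\end{maintheorem}

In the next theorem we follow \cite{NSY}: modules are $\fS$-equivariant and smooth (each element is fixed by the pointwise stabilizer of a finite set), and finite generation is up to symmetry.

\begin{maintheorem}\label{D}
Let $K$ be a field.
\begin{enumerate}
\item In characteristic zero, the Rees algebra $\bigoplus_{n\ge0}\fa^nt^n$ of every $\fS$-ideal $\fa\subset R$ is noetherian. For finitely generated $R$-modules $M'\subset M$ there is a $q$ with
\[
\fa^nM\cap M'=\fa^{n-q}(\fa^qM\cap M')\qquad(n\ge q).
\]
Injective objects of the category of modules locally annihilated by a power of $\fa$ remain injective among all $R$-modules.
\item In characteristic $p>0$, let $\fa\subset K[x_1,x_2,\dots]$ be generated by the orbit of $x_1^2x_2^2(x_1-x_2)^{p-1}$. Then $\fa^n\cap\fh_{p+3}\ne\fa(\fa^{n-1}\cap\fh_{p+3})$ for all $n\ge3$. Thus the Artin--Rees lemma fails, and the Rees algebra of $\fa$ is not noetherian.
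\end{enumerate}
\end{maintheorem}

The last assertion of Theorem~\ref{D}(1) is the property (Inj) on which the local cohomology theory of \cite[\S9]{NSY} rests. Theorem~\ref{B}(1) also gives ideal-theoretic finiteness for moment varieties of mixtures of products; this implication is pointed out in \cite{AKS}. Our proof gives no explicit bounds.

\subsection{Method}
If entries with repeated indices were available, noetherianity would follow from Cohen's theorem and a Reynolds operator. The difficulty is to eliminate these entries.

We adjoin the missing entries of one flattening and homogenize each column separately. Over the origin, only boundedly many columns can be at infinity at once. Fixing these columns gives a chart that is noetherian by invariant theory. From the charts we build a \v Cech-type complex of bounded length, which serves as a derived direct image. We prove a finiteness result for its Tor modules, and show that it differs from the original module only by modules of smaller rank.

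The use of the Reynolds operator comes from \cite{Dr}, where it is credited to Kuttler. Off-diagonal minors and induction on rank appear, at the topological level, in \cite{Dr,DEFM}. The idea of joining a generic and a torsion statement through finiteness of Tor is due to Nagpal, Sam and Snowden \cite{NSS}.

Besides Higman's lemma and Tur\'an's theorem, the proof of Theorem~\ref{A} uses only the following classical facts over $\QQ$; see \cite{GW}. Rational representations of $\GL_r$ are semisimple. If $Y'$ and $Y''$ are generic $u\times r$ and $r\times v$ matrices, then the entries of $Y'Y''$ generate $\QQ[Y',Y'']^{\GL_r}$, and their relations are generated by the $(r+1)$-minors (the first and second fundamental theorems). For $u\ge r$, the products of $q$ maximal minors of $Y'$ span an irreducible representation of $\GL_u$.

\section{Ordered modules}\label{s:prelim}

In \S\S\ref{s:prelim}--\ref{s:apps}, $K$ is a noetherian $\QQ$-algebra. Unadorned tensor products are over $K$, and all tensor products of functors are taken objectwise.

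For $c\ge1$, let $\bO_c$ be the category of totally ordered finite sets with a weakly increasing colouring by $[c]$. Morphisms are the injections preserving order and colour; we write them as inclusions. Subsets inherit the structure of an object. There are finitely many isomorphism classes of each cardinality.

For an FI-algebra $B$ we may consider $B$-modules on $\bO_c$. We call $B$ \emph{strongly noetherian} if, for every $c$, all finitely generated $B$-modules on $\bO_c$ are noetherian. This implies that $B$ is noetherian, because a finitely generated module on FI is finitely generated on $\bO_1$. It passes to quotient algebras. We will prove that the algebras in Theorem~\ref{A} are strongly noetherian.

For a finite set $S$, the \emph{shift} $B^S$ is the FI-algebra $J\mapsto B(S\sqcup J)$. It is generated by the \emph{slices} of the generators of $B$, obtained by fixing some of the indices (possibly none) to be elements of $S$. Slices of a tensor of finite rank have finite rank. Only one slice has the same width as the original tensor.

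For $S\in\bO_c$, the category of morphisms $S\to I$ is equivalent to $\bO_{c+|S|}$, since $S$ cuts the colour classes of $I$ into $c+|S|$ intervals. Thus a $B$-module $X$ on $\bO_c$ gives a $B^S$-module $X^S$ on $\bO_{c+|S|}$. In the other direction, a $B^S$-module $X$ gives a $B$-module
\[
(\Ind_SX)(I)=\bigoplus_{f\colon S\to I}X(f).
\]
The module $\Ind_SB^S$ is free on one generator at $S$.

A module $X$ is finitely generated if and only if every $X(I)$ is a finite $B(I)$-module generated by the images of the $X(I_0)$ with $I_0\subset I$ of size at most some fixed bound. Hence finite generation is preserved by shifts, by $\Ind_S$, and by tensoring with a finitely generated module over the constant algebra $K$.

\begin{lemma}\label{ind}
If $X$ is a noetherian $B^S$-module, then $\Ind_SX$ is a noetherian $B$-module.
\end{lemma}

\begin{proof}
Order the morphisms $S\to I$ lexicographically. Composition with $I\to I'$ strictly preserves this order. For a submodule $X'\subset\Ind_SX$, let $\operatorname{in}(X')(f)$ consist of the $f$-components of those elements of $X'(I)$ whose components at all $f'>f$ vanish. This is a submodule of $X$. If $X'\subset X''$ and $\operatorname{in}(X')=\operatorname{in}(X'')$, then cancelling top components successively shows that $X'=X''$.
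\end{proof}

The next lemma is Cohen's theorem in the form we need.

\begin{lemma}\label{cohen}
An FI-algebra generated by finitely many tensors of width at most one is strongly noetherian.
\end{lemma}

\begin{proof}
We may assume the algebra is a polynomial algebra. Its shifts are of the same kind, so by Lemma~\ref{ind} it suffices to treat ideals. Absorbing the variables of width zero into $K$, we have $B(I)=K[x_{a,i}:a\in[k],\,i\in I]$. Order the variables by $(i,a)$ and the monomials lexicographically. This order is compatible with multiplication and with morphisms of $\bO_c$.

Suppose the ideal $\fa$ is not finitely generated. Choose $g_n\in\fa(I_n)$ outside the ideal generated by $g_1,\dots,g_{n-1}$, with least leading monomial among such elements of $\fa(I_n)$. Monomials are words in the alphabet $[c]\times\NN^k$. By Higman's lemma, there is an infinite subsequence in which each leading monomial is divisible by a translate of each earlier one. As $K$ is noetherian, some leading coefficient in the subsequence lies in the ideal of the earlier ones. That leading term can then be cancelled, a contradiction.
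\end{proof}

\begin{lemma}\label{reynolds}
If $G=\GL_r$ acts rationally on a strongly noetherian FI-algebra $W$, then $W^G$ is strongly noetherian.
\end{lemma}

\begin{proof}
A submodule $X$ of a finitely generated free $W^G$-module generates a submodule $WX$ of the corresponding free $W$-module. The Reynolds operator maps $WX$ onto $X$. So $X\mapsto WX$ preserves strict inclusions.
\end{proof}

\section{The induction}

Let $B$ be generated by finitely many tensors of finite rank. Let $d$ be their largest width and $\nu$ the number of them of width $d$. Choose one, $y$, of width $d$, and choose $r$ such that the admissible $(r+1)$-minors of its last flattening vanish. We prove that $B$ is strongly noetherian by lexicographic induction on $(d,\nu,r)$. The case $d\le1$ is Lemma~\ref{cohen}. If $r=0$, then $y=0$ can be dropped. So assume $d\ge2$ and $r\ge1$. Fix $\rho\ge r$ bounding the ranks of all the generators.

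Let $P$ be the polynomial FI-algebra freely generated by tensors of the same widths as the generators of $B$. Let $A$ be its quotient by
\begin{itemize}
\item the admissible $(\rho+1)$-minors of all flattenings of all generators, and
\item the admissible $(r+1)$-minors of the last flattening $(y_{e,l})$ of $y$.
\end{itemize}
As $B$ is a quotient of $A$, it suffices to treat $A$. Fix $c$. Unless they have been shifted, modules are now on $\bO_c$.

\subsection{Reduction to Tor}
Give all variables of $P$ degree one. Graded modules are always nonnegatively graded. A graded module $X$ is \emph{bounded} if $X(I)$ vanishes in all degrees above a bound independent of $I$. It is \emph{degreewise finite} if each of its graded components is a finitely generated module over the constant algebra $K$. Both properties pass to subquotients and extensions; for the second this uses Lemma~\ref{cohen}. Finitely generated graded $P$-modules are degreewise finite.

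Let $V(I)$ be the free $K$-module on the variables of $P(I)$. Write $\Tor_j(X)$ for the functor $I\mapsto\Tor_j^{P(I)}(X(I),K)$. It is the homology of the Koszul complex $\bigwedge^\bullet V\otimes X$, and it is annihilated by the ideal $P_+$ of the variables. Each $\bigwedge^jV$ is finitely generated over $K$. By the graded Nakayama lemma,
\begin{equation}\label{nak}
X\text{ degreewise finite and }\Tor_0(X)\text{ bounded}\ \Longrightarrow\ X\text{ finitely generated}.
\end{equation}
We will prove:
\begin{equation}\label{goal}
\Tor_1(M)\text{ is bounded for every finitely generated graded $A$-module }M.
\end{equation}
This suffices. If $X$ is a graded submodule of a finitely generated free $A$-module $F$, the exact sequence $\Tor_1(F/X)\to\Tor_0(X)\to\Tor_0(F)$ and \eqref{nak} show that $X$ is finitely generated. For an arbitrary submodule of $F$, apply this to its module of top-degree forms and lift the generators.

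\subsection{Negligible modules}
A \emph{pivot} is an admissible $r\times r$ minor of $(y_{e,l})$. Its \emph{support} is the set of indices occurring in its rows and columns, which has at most $rd$ elements.

Let $X$ be an $A$-module. An element $x\in X(S)$ is \emph{$q$-negligible} if
\[
\Delta_1\cdots\Delta_q\,x=0\quad\text{in }X(I)
\]
for every inclusion $S\subset I$ and all pivots $\Delta_1,\dots,\Delta_q$ with pairwise disjoint supports contained in $I\setminus S$. For $q=0$ this means $x=0$. The module $X$ is \emph{negligible} if each of its elements is $q$-negligible for some $q$.

The \emph{descendants} of $x$ are the elements $\Delta x\in X(S')$, where $S\subset S'$ and $\Delta$ is a pivot with support $S'\setminus S$. Up to isomorphism there are finitely many. For $q\ge1$, the element $x$ is $q$-negligible if and only if all its descendants are $(q-1)$-negligible. Induction on $q$ now shows that negligible modules are closed under extensions. They are clearly closed under subquotients.

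\begin{lemma}\label{negl}
If $X$ is a finitely generated negligible graded $A$-module, then every $\Tor_j(X)$ is bounded.
\end{lemma}

\begin{proof}
Suppose $X$ is generated by finitely many homogeneous $q$-negligible elements, and induct on $q$. The inductive hypothesis applies to the submodule generated by their descendants. By the long exact sequence of Tor, we may divide by this submodule and assume $q=1$.

Then $X$ is a quotient of a finite sum of modules $\Ind_S(A^S/\fc)$, where $\fc(J)$ is generated by the pivots supported in $J$. The algebra $A^S/\fc$ has parameters $(d,\nu,r-1)$, so it is strongly noetherian. By Lemma~\ref{ind},
\[
\textstyle\bigwedge^jV\otimes\Ind_S(A^S/\fc)=\Ind_S\bigl((\bigwedge^jV)^S\otimes A^S/\fc\bigr)
\]
is a noetherian module. Hence so is $\bigwedge^jV\otimes X$. Its subquotient $\Tor_j(X)$ is finitely generated and annihilated by $P_+$, so it is bounded.
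\end{proof}

\section{Adjoining the missing entries}

Let $Q$ be the polynomial FI-algebra on the generators of $P$ other than $y$, modulo the admissible $(\rho+1)$-minors of their flattenings.

Introduce $r$ tensors $z_1,\dots,z_r$ of width $d-1$. For each $p\in[d-1]$, stack their $p$th flattenings on top of one another, and impose the vanishing of the admissible $(\rho+1)$-minors of the stacked matrix. Call the resulting FI-algebra $Z$. For a $(d-1)$-tuple $e$, let $z_e$ be the row vector formed by the $e$-entries of $z_1,\dots,z_r$. For each index $l$, introduce a column vector $w_l$ of $r$ variables and one more variable $s_l$. Put
\[
E(I)=Q(I)\otimes Z(I)[w_l,s_l:l\in I].
\]
The group $G=\GL_r$ acts by $z_e\mapsto z_eg^{-1}$ and $w_l\mapsto gw_l$. It preserves the relations of $Z$, because it replaces a row of a stacked matrix by a linear combination of rows with the same undefined positions.

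Let $D\subset E$ be the $Q$-subalgebra generated by
\[
s_l,\qquad y_{e,l}:=z_ew_l\quad(l\notin e),\qquad\tau_{e,l}:=s_l\,z_ew_l\quad(l\in e).
\]
Thus $D$ is an algebra over $P[s]$. The elements $\tau_{e,l}$ form $d-1$ tensors of width $d-1$, one for each position of $l$ in $e$.

All these tensors have rank at most $r\rho$. Indeed, each flattening of $y$ or of a $\tau$-tensor is a sum of $r$ partial matrices. Each summand either is a column times a row, or comes from a flattening of some $z_a$ by repeating rows, rescaling rows and columns, and forgetting entries. By Laplace expansion, an $(r\rho+1)$-minor of a sum of $r$ matrices lies in the ideal generated by their $(\rho+1)$-minors.

We use two gradings. For the \emph{degree}, the variables of $Q$ and $Z$ have degree one, and $w_l,s_l$ have degree zero. For the \emph{weight}, with values in $\NN^I$, the variable $s_l$ has weight the $l$th unit vector, and all other variables have weight zero. So $\tau_{e,l}$ has degree one and the same weight as $s_l$.

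A \emph{weighted module} is a graded $P[s]$-module $X$ with a compatible $\NN^I$-grading on each $X(I)$, such that the transition maps extend weights by zero. For $S\subset I$ put
\[
X\loc S(I)=X(I)\big/(s_l-1:l\in I\setminus S)X(I).
\]
For fixed $S$, this defines a quotient $X\loc S$ of $X^S$, graded by $\NN^S$. Its component of weight $\gamma$ is the direct limit of the $X(I)_{(\gamma,\beta)}$ over $\beta\in\NN^{I\setminus S}$, under multiplication by the $s_l$. Therefore $X\mapsto X\loc S$ is exact.

\begin{lemma}\label{charts}
For every finite set $S$, the FI-algebra $D\loc S$ is strongly noetherian.
\end{lemma}

\begin{proof}
By exactness, $D\loc S\subset E\loc S$. Let $H\subset D\loc S$ be generated by $Q^S$ and by those $s_l$, $y_{e,l}$, $\tau_{e,l}$ with $l\in S$. Then $D\loc S$ is generated by $H$ and the products $z_ew_l$ with $l\notin S$, where now $e$ is \emph{arbitrary}. Consider
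\[
W(J)=H(J)\otimes Z(S\sqcup J)[w_l:l\in J],
\]
with $G$ acting trivially on $H$. The algebra $W$ is generated by finitely many tensors of finite rank and width at most $d$. Only $\nu-1$ of them have width $d$, since every slice of $y$ used in $H$ has its last index fixed. So $W$ is strongly noetherian by induction, and so is $W^G$ by Lemma~\ref{reynolds}.

By semisimplicity and the first fundamental theorem, $W^G$ is generated by $H$ and the $z_ew_l$ with $l\in J$. Hence the multiplication map $W\to E\loc S$ carries $W^G$ onto $D\loc S$.
\end{proof}

Put $\overline D=D/P_+D$ and $N=(2d-3)r$.

\begin{lemma}\label{fibre}
The algebra $\overline D$ and its shifts are strongly noetherian. If $l_0,\dots,l_N$ are distinct, then $\tau_{e_0,l_0}\cdots\tau_{e_N,l_N}=0$ in $\overline D$.
\end{lemma}

\begin{proof}
The algebra $\overline D$ is generated by $s$ and the $\tau$-tensors. These have finite rank and width less than $d$, so the first claim holds by induction.

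Join distinct $a,b\in\{0,\dots,N\}$ by an edge if $l_b\in e_a$ or $l_a\in e_b$. As $l_a\in e_a$, this graph has at most $(d-2)(N+1)$ edges. By Tur\'an's theorem it has an independent set of size at least $(N+1)/(2d-3)>r$. Take an independent set of size $r+1$. The matrix $(s_{l_b}z_{e_a}w_{l_b})$ indexed by it has determinant zero. Its diagonal entries are the $\tau_{e_a,l_a}$. Its other entries are $s_{l_b}y_{e_a,l_b}\in P_+D$. So the product of the diagonal entries lies in $P_+D$.
\end{proof}

Next we show that extending scalars to $D$ changes a module only negligibly. We need a polarization lemma.

\begin{lemma}\label{polar}
Let $Y$ be a $u\times v$ matrix over a $\QQ$-algebra whose $(r+1)$-minors vanish, with $u,v\ge r$. Let $\xi$ and $\eta$ be $r\times u$ and $v\times r$ matrices of indeterminates. Every product of $q$ minors of $Y$ of size $r$ is a $\QQ$-linear combination of the coefficients of $\det(\xi Y\eta)^q$.
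\end{lemma}

\begin{proof}
By the second fundamental theorem, we may assume $Y=Y'Y''$ with $Y'$ and $Y''$ generic of sizes $u\times r$ and $r\times v$. Then $\det(\xi Y\eta)^q=\det(\xi Y')^q\det(Y''\eta)^q$. The coefficients of $\det(\xi Y')^q$ span a nonzero $\GL_u$-subrepresentation of the span of the $q$-fold products of maximal minors of $Y'$. By irreducibility they span all of it. The same holds for $Y''$. Finally, each $r$-minor of $Y$ is a maximal minor of $Y'$ times one of $Y''$.
\end{proof}

Fix a finitely generated graded $A$-module $M$, and put $\cM=D\otimes_PM$. This is a finitely generated weighted $D$-module. It is also an $A[s]$-module.

\begin{lemma}\label{generic}
The kernel and cokernel of the natural map $M[s]\to\cM$ are negligible $A$-modules.
\end{lemma}

\begin{proof}
\emph{The cokernel.} Let $l\in e$, and let $\Delta$ be a pivot with support disjoint from $e$. Border $\Delta$ by row $e$ and column $l$ of the matrix $(z_{e'}w_{l'})$. The resulting determinant is zero, and all its entries other than $z_ew_l$ come from $P$. Hence $\Delta\tau_{e,l}$ lies in the image of $P[s]$. So an element of $\cM(I)$ of degree at most $q$ in the $\tau$'s is carried into the image of $M[s]$ by any product of $q$ pivots supported outside $I$.

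\emph{The kernel.} Let $x\in M[s](I)$ map to zero. Let $\Omega$ be the $A(I)$-algebra generated by the entries of row vectors $\zeta_e$, column vectors $\omega_l$ (all of length $r$, with indices in $I$) and an $r\times r$ matrix $\Gamma$, subject to the following relations:
\begin{enumerate}
\item[(i)] the $\zeta_e$ satisfy the defining relations of $Z(I)$;
\item[(ii)] $\det\begin{pmatrix}y_{e,l}&\zeta_e\\ \omega_l&\Gamma\end{pmatrix}=0$ whenever $l\notin e$.
\end{enumerate}
The assignments $z_e\mapsto\zeta_e$ and $w_l\mapsto\Gamma^{-1}\omega_l$ define a map $E(I)\to\Omega[s][1/\det\Gamma]$. By (ii), it is a map of $P(I)[s]$-algebras. Since $x$ vanishes in $E(I)\otimes_{P(I)}M(I)$, there is a $q\ge1$ with
\begin{equation}\label{kill}
(\det\Gamma)^q\otimes x=0\quad\text{in }\Omega\otimes_{A(I)}M[s](I).
\end{equation}

We claim that $x$ is $q$-negligible. Let $I\subset I'$, and let $\Delta_1,\dots,\Delta_q$ be pivots with disjoint supports in $I'\setminus I$. Let $\mathcal E$ be the set of their rows and $J$ the set of their columns. The matrix $Y=(y_{e',l'})_{e'\in\mathcal E,\,l'\in J}$ is fully defined. With $\xi,\eta$ as in Lemma~\ref{polar}, set
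\[
\zeta_e\mapsto(y_{e,l'})_{l'\in J}\,\eta,\qquad
\omega_l\mapsto\xi\,(y_{e',l})_{e'\in\mathcal E},\qquad
\Gamma\mapsto\xi Y\eta.
\]
This defines an $A(I)$-algebra map $\Omega\to A(I')[\xi,\eta]$, for the following reasons. By multilinearity in the rows, a relation (i) maps to a combination of $(\rho+1)$-minors of a flattening of $y$. These are admissible because $J\cap I=\emptyset$. By Cauchy--Binet, a relation (ii) maps to a combination of $(r+1)$-minors of the fully defined matrix with rows $\{e\}\cup\mathcal E$ and columns $\{l\}\cup J$. All these minors vanish in $A(I')$.

By \eqref{kill}, every coefficient of $\det(\xi Y\eta)^q$ annihilates $x$ in $M[s](I')$. By Lemma~\ref{polar}, so does $\Delta_1\cdots\Delta_q$.
\end{proof}

\section{A truncated \v Cech complex}

Fix an integer $m\ge0$, to be chosen later. For a weighted module $X$ and $S\subset I$, let $X_S(I)$ be the component of $X\loc S(I)$ of weight $m$ at every $l\in S$. Setting $s_l=1$ gives a restriction map $X_{S\cup\{l\}}(I)\to X_S(I)$ for $l\notin S$.

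Define a complex $\widetilde L(X)(I)$ as follows. A $p$-cochain is a family $x_{S,U}\in X_S(I)$ indexed by pairs of disjoint subsets $S,U\subset I$ with $|U|=p$. The differential is
\[
(\partial x)_{S,U}=\sum_{l\in U}(-1)^{\#\{u\in U:\,u<l\}}
\bigl(\operatorname{res}x_{S\cup\{l\},\,U\setminus\{l\}}-x_{S,\,U\setminus\{l\}}\bigr).
\]
Restrictions commute, so $\partial^2=0$. For $I\subset I'$, define the transition map $x\mapsto x'$ by
\[
x'_{S,U}=\begin{cases}\bigl(\prod_{l\in S\setminus I}s_l^m\bigr)\,x_{S\cap I,\,U}&\text{if }U\subset I,\\ 0&\text{otherwise.}\end{cases}
\]
These maps are compatible with composition. They also commute with $\partial$. This is immediate unless $U\setminus I$ is a single element $l$, and in that case the two terms of $(\partial x')_{S,U}$ indexed by $l$ cancel. Thus $\widetilde L(X)$ is a complex of graded $P$-modules. It is a complex of $A$-modules if $X$ is an $A[s]$-module.

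Let $F^j$ consist of the cochains with $x_{S,U}=0$ whenever $|S|+|U|<j$. It is stable under $\partial$ and the transition maps. We have
\begin{equation}\label{gr}
(F^j/F^{j+1})(I)=\bigoplus_{T\subset I,\ |T|=j}C_T,\qquad C_T=\bigoplus_{S\sqcup U=T}X_S(I).
\end{equation}
Here $C_T$ is the total complex of the cube of restriction maps indexed by the subsets of $T$. On \eqref{gr}, the transition maps preserve the label $(S,U)$ and are induced by those of $X$. Define
\[
L(X)=\widetilde L(X)/F^{N+1}.
\]
This complex lies in cohomological degrees $0,\dots,N$. Each $L^p$ is an exact functor of $X$, and it commutes with the formation of the Koszul complex on $V$. A map that induces isomorphisms on $X\loc S$ for all $|S|\le N$ induces an isomorphism on $L$.

\begin{lemma}\label{formal}
For every $m$ the following hold.
\begin{enumerate}
\item The projection $L(M[s])\to M$, $x\mapsto x_{\emptyset,\emptyset}$, is a quasi-isomorphism.
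\item The terms of $L(M[s])$ and $L(\cM)$ are degreewise finite.
\item The maps $L^p(M[s])\to L^p(\cM)$ have negligible kernel and cokernel.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $X=M[s]$, all restriction maps are isomorphisms. So $C_T$ is acyclic for $T\ne\emptyset$, and $C_\emptyset=M(I)$.

(2) It suffices to treat \eqref{gr} for $j\le N$. In degree $n$, the summand $X_S(I)$ is spanned over $K$ by products of three things: a translate of a generator of $M$, at most $n$ factors that are variables of $P$ or $\tau$'s, and a monomial in $(s_l)_{l\in S}$ with exponents at most $m$. For each $I$ there are finitely many such products. Each one, together with its label $(S,U)$, involves a number of indices bounded independently of $I$.

(3) By Lemma~\ref{generic} and exactness, it suffices to show that $L^p(X)$ is negligible when $X$ is. Every element of $X_S(I)$ is the image of an element of $X(I)$. So the terms of \eqref{gr} are negligible, and $L^p(X)$ is a finite iterated extension of such terms.
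\end{proof}

The next lemma shows that over the origin the truncation loses nothing.

\begin{lemma}\label{coherence}
Let $X$ be a weighted $\overline D$-module such that $X\loc S$ is finitely generated over $\overline D\loc S$ for all $S\in\bO_c$ with $|S|\le N$. Then, for all sufficiently large $m$, the cohomology of $L(X)$ is bounded.
\end{lemma}

\begin{proof}
\emph{Step 1: we may assume $X$ is finitely generated.} There are finitely many isomorphism classes of $S$ with $|S|\le N$. Lift generators of each $X\loc S$ to $X$, and take their homogeneous components. They generate a finitely generated weighted submodule $X'$ with $X'\loc S=X\loc S$ for $|S|\le N$. Thus $L(X')=L(X)$ for every $m$.

\emph{Step 2: Koszul homology on the $s_l$.} Let $T_0\in\bO_c$ have $N+1$ elements. By Lemma~\ref{fibre}, the Koszul homology of $X^{T_0}$ on $(s_l)_{l\in T_0}$ is a finitely generated module over $\overline D^{T_0}/(s_l:l\in T_0)$. By the same lemma, this ring vanishes in every weight that is positive at all $l\in T_0$. Choose $m_0$ bounding the weights, at the indices of $T_0$, of homogeneous generators of this homology. One $m_0$ works for all the finitely many isomorphism classes of $T_0$. The homology then vanishes in all weights $\beta$ with $\beta_l>m_0$ for every $l\in T_0$.

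Now let $T\subset I$ with $|T|>N$, and choose $T_0\subset T$ of size $N+1$. The Koszul complex on $(s_l)_{l\in T}$ is an iterated cone of the one on $(s_l)_{l\in T_0}$, along maps that preserve the weights on $T_0$. So it is acyclic in all weights $\beta$ with $\beta_l>m_0$ for every $l\in T$.

\emph{Step 3: $C_T$ is acyclic for $m\ge m_0$ and $|T|>N$.} Fix integers $m_0\le a_l<b_l$ for $l\in T$, and fix the weights outside $T$. Consider the cube with vertices $X(I)_\beta$, where $\beta_l\in\{a_l,b_l\}$ for $l\in T$, and with edges given by multiplication by $s_l^{b_l-a_l}$.

If all $b_l=a_l+1$, its total complex is a weight component of the Koszul complex, and is acyclic by Step~2. In general, the total complex of a cube is acyclic exactly when the map between a chosen pair of opposite faces is a quasi-isomorphism. Quasi-isomorphisms compose, so subdividing one direction at a time proves acyclicity for all $a_l<b_l$.

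Take $a_l=m$, and let the $b_l$ and the weights outside $T$ tend to infinity. The direct limit is $C_T$, which is therefore acyclic. By \eqref{gr}, $F^{N+1}(I)$ is acyclic. So $\widetilde L(X)\to L(X)$ is a quasi-isomorphism.

\emph{Step 4: the cohomology of $\widetilde L(X)(I)$.} Filter this complex by $|S|$. The graded piece belonging to $S$ is $X_S(I)$ tensored with the augmented cochain complex of the simplex on $I\setminus S$. It is acyclic unless $S=I$. So the cohomology is $X_I(I)$, the component of $X(I)$ of weight $(m,\dots,m)$.

This component is spanned by translates of generators of $X$ times monomials in $s$ and $\tau$. By Lemma~\ref{fibre}, a nonzero monomial involves $\tau_{e,l}$ for at most $N$ values of $l$. The weight allows at most $m$ such factors for each $l$. Its degree is thus at most $Nm$, independently of $I$.
\end{proof}

\section{Proof of Theorem \ref{A}}

It remains to prove \eqref{goal}. We now index complexes homologically, so $L^p$ sits in position $-p$. For a finite complex $\cC$ of graded $P$-modules, let $\Tor_n(\cC)$ be the $n$th homology of the total complex of $\bigwedge^\bullet V\otimes\cC$.

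\emph{Step 1: the choice of $m$.} Each $\Tor_j(\cM)$ is a weighted $\overline D$-module. By exactness, $\Tor_j(\cM)\loc S$ is a subquotient of the finitely generated $D\loc S$-module $(\bigwedge^jV\otimes\cM)\loc S$. It is therefore finitely generated, by Lemma~\ref{charts}. By Lemma~\ref{coherence}, we can choose $m$ so that $L(\Tor_j(\cM))$ has bounded cohomology for all $j\le N+1$.

Consider the double complex $\bigwedge^\bullet V\otimes L(\cM)=L(\bigwedge^\bullet V\otimes\cM)$. Taking Koszul homology first gives a spectral sequence
\[
H^p\bigl(L(\Tor_j(\cM))\bigr)\ \Longrightarrow\ \Tor_{j-p}(L(\cM)),\qquad 0\le p\le N.
\]
Hence
\begin{equation}\label{low}
\Tor_n(L(\cM))\text{ is bounded for all }n\le1.
\end{equation}

\emph{Step 2: the cone.} Let $\cC$ be the cone of $L(M[s])\to L(\cM)$. It lies in positions $-N,\dots,1$. By Lemma~\ref{formal}, its homology modules are degreewise finite negligible $A$-modules, and there is a long exact sequence
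\begin{equation}\label{les}
\cdots\to\Tor_n(M)\to\Tor_n(L(\cM))\to\Tor_n(\cC)\to\Tor_{n-1}(M)\to\cdots.
\end{equation}
The module $\Tor_0(M)$ is bounded, and $\Tor_n(M)=0$ for $n<0$. With \eqref{low}, this shows that $\Tor_n(\cC)$ is bounded for $n\le1$.

\emph{Step 3: the homology of $\cC$ is finitely generated.} We use ascending induction on $n\in\{-N,\dots,1\}$ and the spectral sequence
\begin{equation}\label{ss}
\mathrm E^2_{j,n}=\Tor_j(H_n(\cC))\ \Longrightarrow\ \Tor_{j+n}(\cC).
\end{equation}
Suppose $H_{n'}(\cC)$ is finitely generated for all $n'<n$. By Lemma~\ref{negl}, all $\mathrm E^2_{j,n'}$ with $n'<n$ are bounded. No nonzero differential leaves position $(0,n)$. The finitely many that enter it come from rows $n'<n$. Finally, $\mathrm E^\infty_{0,n}$ is a subquotient of $\Tor_n(\cC)$, which is bounded. So $\mathrm E^2_{0,n}=\Tor_0(H_n(\cC))$ is bounded. By \eqref{nak}, $H_n(\cC)$ is finitely generated.

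\emph{Step 4: conclusion.} By Step~3, Lemma~\ref{negl} applies to every $H_n(\cC)$. So \eqref{ss} shows that $\Tor_n(\cC)$ is bounded for \emph{all} $n$, in particular for $n=2$. By \eqref{les} and \eqref{low}, $\Tor_1(M)$ is bounded. This proves \eqref{goal} and completes the induction. \qed

\section{Applications in characteristic zero}\label{s:apps}

Suppose $B'$ is generated in width at most one. Then every tensor in $B'$ has finite rank. Indeed, a tensor of width $d\ge1$ can be written as
\[
y_{i_1\dots i_d}=\sum_{a=1}^{\rho}u^{(a,1)}_{i_1}\cdots u^{(a,d)}_{i_d}
\]
with tensors $u^{(a,p)}$ of width one. Every fully defined submatrix of a flattening then factors through a free module of rank $\rho$.

\begin{proof}[Proof of Theorem \ref{B}(1)]
Let $\varphi\colon B\to B'$ be a morphism. Choose $\rho$ bounding the ranks of the images of a finite set of generators of $B$. Let $\mathfrak r\subset B$ be generated by the admissible $(\rho+1)$-minors of the flattenings of these generators. Each minor involves a bounded number of indices, so $\mathfrak r$ is finitely generated. We have $\mathfrak r\subset\ker\varphi$, and $B/\mathfrak r$ is noetherian by Theorem~\ref{A}. Hence $\ker\varphi/\mathfrak r$ is finitely generated, and so is $\ker\varphi$. The image is a quotient of $B/\mathfrak r$, so it is noetherian.
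\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $V(I)$ be the span of variables $\sigma_{ij}=\sigma_{ji}$ for $i,j\in I$. Apply Theorem~\ref{B}(1) to the map on $\operatorname{Sym}(V)$ given by
\[
\sigma_{ij}\mapsto\sum_{a=1}^k\lambda_{ia}\lambda_{ja}+\delta_{ij}\psi_i.
\]
Its kernel at $[n]$ is $\mathfrak p_{k,n}$, and finite generation of the kernel is the first claim.

The image $B$ is noetherian. So each homology module of the Koszul complex $\bigwedge^\bullet V\otimes B$ is finitely generated over $B$. Being annihilated by the variables, it is a finitely generated FI-module over $K$, and so it lives in finitely many degrees. The dimension of a finitely generated FI-module is eventually polynomial in $n$ \cite{CEF}. This gives the remaining claims.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}(1)]
We show that every subalgebra $B_\infty\subset R[t]$ generated by finitely many $\fS$-orbits is noetherian. Here $\fS$ fixes $t$. Regard the orbit representatives as tensors in the FI-algebra $I\mapsto K[t,x_{a,i}:a\in[k],\,i\in I]$. They generate an FI-subalgebra $B$ with $\bigcup_nB([n])=B_\infty$. It is noetherian by Theorem~\ref{B}(1).

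Let $X_\infty$ be a $B_\infty$-module with finitely many generators $v_j$, where $v_j$ is fixed by the pointwise stabilizer of $[n_j]$. Let $X([n])$ be the $B([n])$-span of the $\sigma v_j$ with $\sigma[n_j]\subset[n]$. This defines a finitely generated $B$-module with union $X_\infty$. A submodule of $X_\infty$ is determined by its intersections with the $X([n])$, and these form a submodule of $X$. So $X_\infty$ is noetherian.

By Cohen's theorem, $\fa$ is generated by finitely many orbits, so the above applies to $R[\fa t]$. The submodule $\bigoplus_n(\fa^nM\cap M')$ of $\bigoplus_n\fa^nM$ is therefore generated in degrees at most some $q$. This is the Artin--Rees statement.

Finally, let $X$ be injective among the modules locally annihilated by a power of $\fa$. By Baer's criterion, it suffices to extend a map $M'\to X$ along an inclusion $M'\subset M$ of finitely generated modules. The map kills $\fa^nM'$ for some $n$, and hence kills $\fa^{n+q}M\cap M'$. It therefore extends to $M/\fa^{n+q}M$.
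\end{proof}

\section{Counterexamples in positive characteristic}

Products along cycles were used to construct non-noetherian subalgebras in characteristic two, following ideas of Vaughan-Lee; see the account in \cite{CK}. We use them to obtain failure of the Artin--Rees lemma and of finite presentation.

Let $K$ be a nonzero $\mathbb F_p$-algebra. Put $h=p+3$ and, for $i\ne j$,
\[
f_{ij}=f_{ji}=x_i^2x_j^2(x_i-x_j)^{p-1}=\sum_{u=2}^{h-2}x_i^ux_j^{h-u}.
\]
For a loopless multigraph $\Gamma$, let $f_\Gamma$ be the product of the $f_{ij}$ over its edges. Let $B$ be the span of the $f_\Gamma$. Write $[\mu]g$ for the coefficient of $\mu$ in $g$. Direct calculation gives, for distinct $i,j,l$,
\begin{equation}\label{contract}
[x_l^h]\,f_{il}f_{lj}=f_{ij},\qquad
[x_i^hx_j^h]\,f_{ij}^2=p=0,\qquad
[x_i^{h+1}x_j^{h-1}]\,f_{ij}^2=p-1=-1.
\end{equation}
In particular, for a cycle $\Gamma$, the coefficient of $\prod_{l\in\Gamma}x_l^h$ in $f_\Gamma$ is zero.

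Fix $n\ge3$. For distinct $i,j\in[n]$, define linear functionals
\[
\phi=\Bigl[x_1^{h+1}x_2^{h-1}\prod_{l=3}^nx_l^h\Bigr],\qquad
\psi_{ij}=[\mu_{ij}],\quad\text{where }\ \mu_{ij}=x_i^2x_j^{h-2}\prod_{l\in[n]\setminus\{i,j\}}x_l^h.
\]

\begin{lemma}\label{ham}
We have $\phi(f_\Gamma)=-1$ if $\Gamma$ is a Hamiltonian cycle on $[n]$, and $\phi(f_\Gamma)=0$ otherwise. We have $\psi_{ij}(f_\Gamma)=1$ if $\Gamma$ is a Hamiltonian path on $[n]$ from $i$ to $j$, and $\psi_{ij}(f_\Gamma)=0$ otherwise.
\end{lemma}

\begin{proof}
If $x_l$ has exponent at least $h-1$ in a monomial of $f_\Gamma$, then $l$ has degree at least two in $\Gamma$.

Suppose $\phi(f_\Gamma)\ne0$. Then $\Gamma$ has $n$ edges and all vertices in $[n]$ have degree at least two. So $\Gamma$ is a disjoint union of cycles covering $[n]$. By homogeneity, $1$ and $2$ lie on the same cycle. Any other cycle contributes a factor zero. For a Hamiltonian cycle, \eqref{contract} gives the value $-1$.

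Suppose $\psi_{ij}(f_\Gamma)\ne0$. Then $\Gamma$ has $n-1$ edges, and counting degrees shows that it is a disjoint union of a path from $i$ to $j$ and some cycles, covering $[n]$. By \eqref{contract}, the path contributes $1$ and each cycle contributes $0$.
\end{proof}

Put $c_n=f_{12}f_{23}\cdots f_{n1}$.

\begin{proof}[Proof of Theorem \ref{D}(2)]
The polynomial $c_n$ is homogeneous of degree $nh$ in $n$ variables, and its coefficient of $\prod_lx_l^h$ is zero. So $c_n\in\fa^n\cap\fh_h$.

The degree $nh$ part of $\fa(\fa^{n-1}\cap\fh_h)$ is spanned by elements $f_{ij}g$ with $g\in B\cap\fh_h$. By Lemma~\ref{ham}, $\phi(f_{ij}g)$ equals $-\psi_{ij}(g)$ if $i,j\in[n]$, and is zero otherwise. Also $\psi_{ij}$ vanishes on $\fh_h$, because $\mu_{ij}\notin\fh_h$. So $\phi$ vanishes on $\fa(\fa^{n-1}\cap\fh_h)$, whereas $\phi(c_n)=-1$. In particular, the ideal $\bigoplus_n(\fa^n\cap\fh_h)t^n$ of the Rees algebra is not finitely generated.
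\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(2)]
First keep the assumption that $K$ is a nonzero $\mathbb F_p$-algebra. Let $\mathcal U$ be the union of the $\fS$-orbits of
\[
f_{12}f_{23}f_{45}-f_{13}f_{42}f_{25}\qquad\text{and}\qquad f_{12}f_{23}f_{31}.
\]
Let $P$ be the polynomial ring in variables $Y_{ij}$, $G_{ab}$ and $H_{ab,u}$, where $\{i,j\}$ and $\{a,b\}$ are two-element sets and $u\in\mathcal U$. There are finitely many orbits of variables, so this defines a finitely generated FI-algebra. Define $\pi\colon P\to K[x_i,t_i]$ by
\[
Y_{ij}\mapsto f_{ij},\qquad G_{ab}\mapsto t_at_bf_{ab},\qquad H_{ab,u}\mapsto t_at_b\,u.
\]
We show that, for every $n\ge3$, the kernel of $\pi$ is not generated by polynomials of degree at most $n$.

Fix $a=n+1$ and $b=n+2$. Modulo the ideal of $B$ generated by $\mathcal U$, we can move vertices one at a time from the cycle $c_n$ to the path from $a$ to $b$. When the cycle has become a triangle, the product is zero. So $f_{ab}c_n$ lies in this ideal, and $\ker\pi$ contains an element
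\[
g_n=G_{ab}Y_{12}Y_{23}\cdots Y_{n1}-\sum_uH_{ab,u}\,q_u(Y).
\]
Let $\Phi\colon P\to K$ be the sum of the coefficients of the monomials $G_{ab}Y_\Gamma$, where $\Gamma$ runs over the Hamiltonian cycles on $[n]$. Then $\Phi(g_n)=1$, and $\Phi$ vanishes in degrees at most $n$. It remains to show that $\Phi(vg)=0$ for every variable $v$ and every $g\in\ker\pi$. This is clear unless $v=G_{ab}$, or $v=Y_{ij}$ with $i,j\in[n]$. For those we claim that, for all $g\in P$,
\[
\Phi(G_{ab}\,g)=-\phi(\pi g),\qquad
\Phi(Y_{ij}\,g)=[t_at_bx_a^2x_b^{h-2}\mu_{ij}]\,\pi g.
\]

The first identity is Lemma~\ref{ham}. For the second, the degree in $t$ shows that we need only check the monomials $G_{ab}Y_\Gamma$ and $H_{ab,u}Y_\Gamma$. As in Lemma~\ref{ham}, a multigraph can contribute to the right side only if it has degree one at $a,b,i,j$, degree two at the other vertices of $[n]$, and no further vertices. There are three cases.
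\begin{itemize}
\item For $G_{ab}Y_\Gamma$, the degree condition forces $\Gamma$ to avoid $a$ and $b$. The right side is then $\psi_{ij}(f_\Gamma)$, which equals the left side by Lemma~\ref{ham}.
\item For $H_{ab,u}Y_\Gamma$ with $u$ a triangle, the triangle must be a connected component on which all exponents are $h$. It contributes zero.
\item For $H_{ab,u}Y_\Gamma$ with $u$ a binomial, the two graphs in $u$ have the same vertex degrees. Their vertex $l$ of degree two must be absent from $\Gamma$ and have exponent $h$. But $[x_l^h]u=0$ by \eqref{contract}.
\end{itemize}
This proves the claim, so $\ker\pi$ is not finitely generated.

Finally, if $K$ is any noetherian ring that is not a $\QQ$-algebra, then $K/pK\ne0$ for some prime $p$. The example over $K/pK$ is also a morphism of finitely generated FI-algebras over $K$.
\end{proof}

\end{document}
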